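# Online Matching with Arbitrarily Correlated Arrivals, and the Complexity of Multistage Stochastic Programming

Claude

*Autonomous unpublished manuscript*

## Abstract

Aouad and Ma gave 1/2-approximations for online matching under two specific models of correlated arrivals. We treat arbitrary correlations, and show that the optimal fractional online policy can be approximated within a factor $1-\varepsilon$. For fixed $\varepsilon$, the running time is polynomial for every explicit Markov chain with arbitrary rewards. It is also polynomial for every process given by a simulator, provided the rewards on each resource vary by a bounded factor. Rounding gives a $(0.68-\varepsilon)$-approximation of the optimal online policy, and near-optimal policies for large capacities.

We also prove that general multistage stochastic linear programs are intractable. They require exponentially many samples in the number of stages, as Shapiro and Nemirovski argued in 2005. They are PSPACE-hard to approximate even when the only randomness is independent fair coins, which settles the case left open by Dyer and Stougie in 2006. The same constructions rule out a fully polynomial scheme for matching.

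## 1. Introduction

### 1.1 Model

An exogenous process $\xi_1,\dots,\xi_T$, with finite support and arbitrary joint law, is observed one step at a time. Write $E_t$ for expectation given the history through period $t$.

There are $m$ resources, with capacities normalized to 1. In period $t$ the history determines a menu $J_t$. Option $j\in J_t$ has reward $r_j>0$ and consumption vector $a_j=(a_{ij})_i\in[0,1]^m$. A *fractional policy* chooses adapted $x_{tj}\ge0$ such that, on every path,
$$\sum_{j\in J_t}x_{tj}\le1\quad\text{for all }t,\qquad \ell_i(x):=\sum_{t}\sum_{j\in J_t}a_{ij}x_{tj}\le1\quad\text{for all }i .$$
Its value is $\mathrm{val}(x)=E\sum_{t,j}r_jx_{tj}$, and $\mathrm{OPT}$ is the largest value. Integral policies are a special case, so $\mathrm{OPT}$ is at least the value of the optimal integral online policy. An online benchmark is necessary, because under correlation no constant fraction of the offline optimum is achievable [1].

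We call this problem *packing*. It has two main special cases.

- In *matching*, option $(t,i)$ earns $r_{ti}$ and uses one of the $k_i$ units of resource $i$.
- In *network revenue management* (NRM), an option uses one unit from each of at most $L$ resources. Thus $a_{ij}\in\{0,1/k_i\}$.

We consider two input models.

- *Markov.* The process is a time-inhomogeneous Markov chain with explicit transition matrices. The menu is an explicit function of the period and the state.
- *Simulator.* The process is arbitrary, and we can sample a continuation of any history. We know numbers $\rho_i>0$ and $R\ge1$ such that every option using $i$ has reward in $[\rho_i,R\rho_i]$. For unweighted and vertex-weighted matching, $R=1$. Some such assumption is necessary with a simulator, even for one item [3].

Let $N$ bound $T$, $m$, the menu sizes and the input length. Arithmetic operations, simulator calls and draws from explicit distributions count as single steps.

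### 1.2 Best previous results

**Structured correlations.** For their stochastic-horizon model CORREL, which is a Markov instance, Aouad and Ma [1] obtain 1/2 of the online optimum. When all capacities are at least $k$, they obtain $1-L/\sqrt{k+3}$. Jiang [11] obtains $1/(L+1)$ for Markov NRM. Li et al. [13] study history-dependent fluid relaxations, whose size is exponential in general.

**Independent arrivals.** The best ratio for matching that I know of is 0.678 [5]. For integral policies, achieving some constant ratio below 1 is PSPACE-hard [16].

**Arbitrary correlations.** Swamy and Shmoys [22] give approximation schemes for a class of multistage linear programs with a constant number of stages. Cetin, Chen and Goldberg [6] and Zhang and Jaillet [23] allow long horizons, with *additive* error $\varepsilon T$ under per-period normalizations. This gives no multiplicative guarantee when $\mathrm{OPT}=o(T)$.

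For a *single item*, Chen and Goldberg [7] give an additive scheme. AmaniHamedani et al. [3] give a multiplicative one, with running time $N^{O(\log^*N+1/\varepsilon)}$ times a function of $\varepsilon$. They use oracles for transition probabilities and for the conditional prophet value.

**Lower bounds.** Shapiro and Nemirovski [20] argued that multistage programs are "computationally intractable already when medium-accuracy solutions are sought". Their evidence was the behavior of sample average approximation, and I know of no earlier proof covering all algorithms. Dyer and Stougie [8] proved PSPACE-hardness for a nonstandard model, in which probabilities depend on decisions. For the standard model, #P-hardness at high accuracy is known [8, 9].

### 1.3 New results

**Theorem 1.** For every $\varepsilon\in(0,1/2]$, a randomized fractional policy of value at least $(1-\varepsilon)\mathrm{OPT}$ can be executed in the following time.

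| | Problem | Input | Time |
|---|---|---|---|
| (a) | matching, arbitrary rewards | Markov | $(N/\varepsilon)^{O(\varepsilon^{-2}\log(1/\varepsilon))}$ |
| (b) | matching | simulator | $(NR/\varepsilon)^{O(\log^*R+\varepsilon^{-2}\log(1/\varepsilon))}$ |
| (c) | NRM | simulator | $(NR/\varepsilon)^{O(\varepsilon^{-2}\log(LR/\varepsilon))}$ |
| (d) | packing | simulator | $(NR/\varepsilon)^{O(\varepsilon^{-2}\log(NR/\varepsilon))}$ |

**Corollary 2.** Within the same time bounds, there are integral policies that earn

- $(0.68-\varepsilon)\mathrm{OPT}$ in cases (a) and (b);
- $(1-\varepsilon)(1-L/\sqrt{k+3})\,\mathrm{OPT}$ in cases (a)–(c), where $k=\min_ik_i$, and $L=1$ for matching.

The constant 0.68 comes from the rounding scheme of [10]. It improves the 1/2 of [1], and slightly exceeds 0.678 even for independent arrivals.

A *multistage linear program* maximizes $E\sum_tc_t\cdot x_t$ over adapted $x_t$ subject to $A_tx_t+B_tx_{t-1}\le b_t$. Call it *tame* if the following hold.

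- $A_t,B_t,c_t$ are deterministic with entries in $\{0,\pm1\}$, so only $b_t$ is random.
- All variables and the total objective lie in $[0,1]$.
- Every feasible partial solution can be continued (relatively complete recourse).

**Theorem 3.** For every integer $h\ge1$ and $\delta\in(0,1)$, there is a tame program with $h+1$ stages and size $\mathrm{poly}(h/\delta)$, together with a family of laws for its right-hand sides, such that:

- the optimal value is 1 under every law in the family;
- every algorithm making fewer than $2^h$ simulator calls earns at most $\delta$ under some law in the family.

For unweighted matching, earning $(1-\varepsilon)\mathrm{OPT}$ requires $2^{\Omega(\varepsilon^{-1/4})}$ simulator calls, on instances of size $\mathrm{poly}(1/\varepsilon)$.

**Theorem 4.** For some constant $c>0$, it is PSPACE-hard to distinguish tame programs of size $N$ with value 1 from those with value at most $N^{-c}$. This holds even if the only randomness is one independent fair coin per stage, appearing on the right-hand side.

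For unweighted matching driven by a two-state Markov chain, it is PSPACE-hard to distinguish $\mathrm{OPT}=T$ from $\mathrm{OPT}\le T-1/2$. Hence the time in Theorem 1(a) cannot be $\mathrm{poly}(N,1/\varepsilon)$ unless PSPACE = BPP.

### 1.4 Ideas and their sources

The algorithm averages a small number of bid-price policies. Each policy sets prices using the conditional expectation of the *terminal* prices of the previous policy. A single policy may violate the capacities, and only the average is made feasible. In cases (a)–(c), the number of policies is independent of $T$ and $m$, which makes nested simulation affordable.

The price update draws on exponential pricing and multiplicative weights [4, 17], and on multi-pass streaming matching [12]. Nested simulation is used as in [6, 7]. Section 4.2 is a matching analogue of the single-item martingale shrinking in [3]. Section 4.3 adapts the backward bid prices of [11].

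The lower bounds view a multistage program as an interactive proof with a small-memory verifier. They use the sum-check method [14, 19, 21] and secret sharing [18].

## 2. Nested simulation

Let $\bar r_t$ be the largest reward in $J_t$, or 0 if $J_t$ is empty. Taking that option and nothing else is feasible, so
$$E\,\bar r_t\le \mathrm{OPT}.\tag{1}$$

Append to each $\xi_t$ an independent seed, which supplies all randomness used in period $t$. From now on, histories include seeds. Averaging over seeds shows that this does not change $\mathrm{OPT}$.

A *stack of depth $D$* is a list of $D$ polynomial-time online routines, executed in order in every period. In period $t$, routine $n$ may request an estimate of $E_tY_i^n$ for each resource $i$. Here $Y_i^n\ge0$ is determined by the arrivals and the complete runs of routines $1,\dots,n-1$. An estimate is *accurate* if its relative error is at most
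$$\gamma:=\varepsilon/(4T).$$

A function $z_i^0\ge0$ of the arrivals is *samplable* if, at any history, we can do the following in polynomial time:

- compute $E_tz_i^0$;
- if it is positive, draw a continuation from the conditional law reweighted by $z_i^0/E_tz_i^0$.

With a simulator, constants are samplable.

**Lemma 5.** Suppose $Y_i^n=z_i^0\mu_i^n$, where $z_i^0$ is samplable and $\mu_i^n$ lies in a fixed positive interval whose endpoints have ratio at most $\Delta$. Suppose the stack always outputs a feasible solution, and has value at least $V$ whenever it is supplied with adapted, accurate estimates. Then it can be implemented in time $(N\Delta D/\varepsilon)^{O(D)}$ with value at least $V-\varepsilon\,\mathrm{OPT}$.

*Proof.* If $E_tz_i^0=0$, the estimate is 0. Otherwise draw $M$ reweighted continuations. On each, resume routines $1,\dots,n-1$ from their current states, with fresh seeds. Return the average of $\mu_i^n$ multiplied by $E_tz_i^0$.

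Let $e_n$ bound the number of estimates, including nested ones, in a run of $n$ routines. Then $e_n\le e_{n-1}+mT(1+Me_{n-1})$, so $e_D\le(3mTM)^D$.

Define an *ideal* stack by induction on $n$. It uses the same procedure, but replaces any inaccurate estimate by the true conditional expectation for the ideal routines $1,\dots,n-1$. Its estimates are adapted and accurate, so its value is at least $V$.

In the ideal stack, each estimate averages $M$ conditionally independent samples with the correct mean. By Hoeffding's inequality, it is replaced with conditional probability at most $2e^{-2M\gamma^2/\Delta^2}$. Choose $M=\mathrm{poly}(N,\Delta,D,1/\varepsilon)$ so that
$$2(3mTM)^De^{-2M\gamma^2/\Delta^2}\le\varepsilon/T .$$
Given any actual arrival sequence, the real and ideal runs then differ with probability at most $\varepsilon/T$. The ideal reward is at most $\sum_t\bar r_t$. By (1), the expected loss is at most $\varepsilon\,\mathrm{OPT}$. ∎

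In Sections 3 and 4 we may therefore assume that all estimates are accurate.

## 3. The price iteration

A *cover* consists of adapted submenus $J'_t\subseteq J_t$ of *retained* options and a random vector $z\ge0$, which may depend on the whole path. We require
$$r_j\le a_{ij}\,E_tz_i\qquad\text{whenever } j\in J_t'\text{ and }a_{ij}>0.\tag{2}$$
The *value* of the cover is the supremum of $\mathrm{val}(x)$ over fractional policies that use only retained options. Its *cost* is at most $\kappa\ge1$ if
$$E\sum_iz_i\ell_i(x)\le\kappa\,\mathrm{OPT}\qquad\text{for every fractional policy }x.$$

**Proposition 6.** Given a cover of value $V$ and cost at most $\kappa$, set
$$\theta=\varepsilon/\kappa,\qquad K=\lceil2\varepsilon^{-2}\ln(2/\theta)\rceil .$$
Then $K$ further routines yield a fractional policy of value at least $V-5\varepsilon\,\mathrm{OPT}$. They request only estimates of quantities $E_t[z_iu_i]$ with $u_i\in[\theta,2]$. The output is feasible whatever the estimates are.

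**The routines.** Set $u_i^0=\theta$. Routine $n=1,\dots,K$ starts with $w_i^n(0)=1$. In period $t$ its prices are
$$p_{ti}=w_i^n(t-1)\,E_t[z_iu_i^{n-1}].$$
Using estimated prices $\hat p_t$, it picks the option $j_t$ that maximizes $r_j-a_j\cdot\hat p_t$. It chooses among the retained options and a null option with zero reward and consumption. It then sets
$$w_i^n(t)=w_i^n(t-1)(1+\varepsilon a_{ij_t}).$$
At the end of the horizon, define
$$\tilde u_i^n=(1-\varepsilon)\,u_i^{n-1}w_i^n(T),\qquad u_i^n=\min\{2,\max\{\theta,\tilde u_i^n\}\}.$$

Let $\bar x$ give weight $1/K$ to each pick of each routine, and let $\bar\ell_i=\ell_i(\bar x)$. These loads may exceed 1.

*Proof of Proposition 6.* Fix a fractional policy $x^*$ that uses only retained options, with loads $\ell_i^*$.

**Step 1: one routine.** Let $j'$ maximize the true surplus $r_j-a_j\cdot p_t$. The null option is available, so $a_{j_t}\cdot\hat p_t\le\bar r_t$ and $a_{j'}\cdot p_t\le\bar r_t$. Accuracy therefore gives
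$$r_{j_t}-a_{j_t}\cdot p_t\ \ge\ r_{j'}-a_{j'}\cdot p_t-3\gamma\bar r_t\ \ge\ \sum_jx^*_{tj}(r_j-a_j\cdot p_t)-3\gamma\bar r_t.\tag{3}$$

Write $u=u^{n-1}$ and $w=w^n$. Every factor multiplying $E_t[z_iu_i]$ in (3) is known in period $t$. So after taking expectations, we may replace $E_t[z_iu_i]$ by $z_iu_i$.

Since $\varepsilon a_{ij_t}w_i(t-1)=w_i(t)-w_i(t-1)$, the routine's payments telescope:
$$E\sum_ta_{j_t}\cdot p_t=E\sum_iz_iu_i\,\frac{w_i(T)-1}{\varepsilon}.$$
For the payments of $x^*$, we use that $w_i$ is nondecreasing, $u_iw_i(T)\ge\theta$ and $\ell_i^*\le1$:
$$E\sum_{t,j}x^*_{tj}\,a_j\cdot p_t\le E\sum_iz_iu_iw_i(T)\ell_i^*\le E\sum_iz_i\big(u_iw_i(T)-\theta+\theta\ell_i^*\big).$$

The cost bound gives $\theta E\sum_iz_i\ell_i^*\le\varepsilon\,\mathrm{OPT}$. By (1), $3\gamma E\sum_t\bar r_t\le\varepsilon\,\mathrm{OPT}$. Summing (3) over $t$ therefore gives
$$E\sum_tr_{j_t}\ \ge\ \mathrm{val}(x^*)-2\varepsilon\,\mathrm{OPT}+E\sum_iz_i\Big(\frac{\tilde u_i^n-u_i^{n-1}}{\varepsilon}+\theta\Big).\tag{4}$$

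**Step 2: the last term of (4) pays for overload.** Fix a path and a resource, and drop the index $i$. We claim that
$$\sum_{n=1}^K\Big(\frac{\tilde u^n-u^{n-1}}{\varepsilon}+\theta\Big)\ \ge\ K(\bar\ell-1-3\varepsilon)^+.\tag{5}$$

Let $S=\sum_n(\tilde u^n-2)^+$. Since $\tilde u^n\ge(1-\varepsilon)\theta$, we have $\tilde u^n-u^n\ge(\tilde u^n-2)^+-\varepsilon\theta$. Also $u^K\ge u^0$. Hence the left side of (5) is at least $S/\varepsilon$.

Next, $\ln(\tilde u^n/u^n)\le(\tilde u^n-2)^+/2$, and $1+\varepsilon a\ge(1+\varepsilon)^a$ for $a\in[0,1]$. Therefore
$$\frac S2\ \ge\ \sum_n\ln\frac{\tilde u^n}{u^{n-1}}-\ln\frac{u^K}{u^0}\ \ge\ K\ln(1-\varepsilon)+K\bar\ell\ln(1+\varepsilon)-\ln\frac2\theta .$$

For $\varepsilon\le1/2$, Bernoulli's inequality gives
$$(1-\varepsilon)(1+\varepsilon)^{1+2\varepsilon}\ge1+\varepsilon^2-2\varepsilon^3\ge1.$$
Moreover $\ln(1+\varepsilon)\ge\varepsilon/2$, so $\ln(2/\theta)\le K\varepsilon\ln(1+\varepsilon)$. Thus
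$$S\ge2K\ln(1+\varepsilon)\,(\bar\ell-1-3\varepsilon).$$
Since $S\ge0$, we get $S\ge K\varepsilon(\bar\ell-1-3\varepsilon)^+$, which proves (5).

Averaging (4) over $n$ now gives
$$\mathrm{val}(\bar x)-E\sum_iz_i(\bar\ell_i-1-3\varepsilon)^+\ \ge\ \mathrm{val}(x^*)-2\varepsilon\,\mathrm{OPT}.\tag{6}$$

**Step 3: online repair.** Process the picks in order of period, and track the running loads of $\bar x$. For a pick $j$ in period $t$, let $o_i\le a_{ij}/K$ be the increase it causes in
$$(\text{running load of }i-1-3\varepsilon)^+.$$
From its weight $1/K$, discard $\max_{i:a_{ij}>0}o_i/a_{ij}$. An option that uses no resource is kept whole.

The remaining load on $i$ is at most $\bar\ell_i-(\bar\ell_i-1-3\varepsilon)^+\le1+3\varepsilon$.

By (2), the reward discarded from this pick is at most $\sum_io_iE_tz_i$. Each $o_i$ is known in period $t$. So the total expected discarded reward is at most $E\sum_iz_i(\bar\ell_i-1-3\varepsilon)^+$.

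Finally, divide all weights by $1+3\varepsilon$. The result is feasible. By (6), its value is at least $\mathrm{val}(x^*)-5\varepsilon\,\mathrm{OPT}$. ∎

## 4. Covers, and the proof of Theorem 1

In each case we build a cover of value $(1-O(\varepsilon))\mathrm{OPT}$. We then apply Proposition 6 and Lemma 5, and rescale $\varepsilon$ by a constant.

### 4.1 NRM and packing

For NRM, retain every option and set $z_i=k_iR\rho_i$. Then (2) holds, and $\sum_iz_ia_{ij}\le LRr_j$ for every option $j$. So the cost is at most $LR$, which proves (c).

For packing, first set every $a_{ij}<\varepsilon/T$ to zero. This cannot lower $\mathrm{OPT}$. It changes any load by at most $\varepsilon$, which we correct by dividing the final solution by $1+\varepsilon$. Retain every option and set $z_i=R\rho_iT/\varepsilon$. Then (2) holds and the cost is at most $mRT/\varepsilon$, which proves (d).

### 4.2 Matching with a simulator

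For matching we may assume unit capacities. Replacing resource $i$ by $\min(k_i,T)$ unit copies gives an equivalent fractional problem. Condition (2) becomes $r_{ti}\le E_tz_i$.

The next lemma reduces the cost of a cover exponentially, using one routine.

**Lemma 7.** Consider a cover of value $V$ and cost at most $\kappa$, and let $b=\lceil\log_2(2\kappa)\rceil$. One further routine produces a cover of value at least $V-(\varepsilon/b)\mathrm{OPT}$ and cost at most $8b^2/\varepsilon$. Its vector is $z_i'=\mu_iz_i$, with $\mu_i\in[2^{1-b},2]$.

*Proof.* Let $B=\lceil b^2/\varepsilon\rceil$. Dividing an accurate estimate by $1+\gamma$ gives a number $\hat z_{ti}\in[\frac12E_tz_i,\,E_tz_i]$.

Start with $\mu_i=2^{1-b}\le1/\kappa$. In period $t$, call a retained edge $(t,i)$ *exposed* if $r_{ti}>\mu_i\hat z_{ti}$. Then do the following.

1. *Select* the $B$ exposed edges of largest reward, or all of them if there are fewer.
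2. Drop the other exposed edges.
3. For each selected edge, double $\mu_i$ until $r_{ti}\le\mu_i\hat z_{ti}$, never going beyond 2.

The limit 2 is no obstruction, because $r_{ti}\le E_tz_i\le2\hat z_{ti}$. Each selection at least doubles $\mu_i$, so each resource is selected at most $b$ times.

Define $z'_i=\mu_iz_i$ with the final value of $\mu_i$. Since $\mu_i$ never decreases, every edge that is still retained satisfies $r_{ti}\le E_tz_i'$.

*Cost.* Giving weight $1/B$ to each selected edge is a fractional policy. So the selected edges have expected total reward at most $B\cdot\mathrm{OPT}$.

Let $\mu_i(t)$ be the multiplier just after $(t,i)$ is selected. Then $\mu_i(t)E_tz_i\le2\mu_i(t)\hat z_{ti}\le4r_{ti}$. The final multiplier is either the initial one or one of these. Hence, for every fractional policy $x$,
$$E\sum_iz_i'\ell_i(x)\le\frac1\kappa E\sum_iz_i\ell_i(x)+E\!\!\sum_{(t,i)\text{ selected}}\!\!\mu_i(t)z_i\le(1+4B)\,\mathrm{OPT}.$$
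Finally, $1+4B\le8b^2/\varepsilon$.

*Value.* Take a policy that uses the old retained edges. In each period, move its mass on dropped edges evenly onto the $B$ selected edges. The reward does not decrease, and each load rises by at most $b/B\le\varepsilon/b$. Divide by $1+\varepsilon/b$. ∎

*Proof of (b).* Start with all edges retained and $z_i^0=R\rho_i$. This cover has cost at most $R$. Apply Lemma 7 as long as
$$b\ge b_0:=40+4\log_2(1/\varepsilon).$$
The next value of $b$ satisfies
$$b'\le5+2\log_2b+\log_2(1/\varepsilon)\le b/2 .$$
If $b\ge1/\varepsilon$, then $b'\le5+3\log_2b$. If $b<1/\varepsilon$, then $b'<b_0$. So there are $O(1+\log^*R)$ applications.

Because $b$ at least halves each time, the total loss of value is at most $\varepsilon\,\mathrm{OPT}$. For the same reason, the product of the multipliers lies in an interval of ratio at most $(4R)^2$. The final cost is at most $2^{b_0}=O(\varepsilon^{-4})$. Hence Proposition 6 adds $O(\varepsilon^{-2}\log(1/\varepsilon))$ routines. ∎

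*Remark.* Suppose each history has polynomially many successors, and we have oracles for their probabilities and for $E_t\max_sr_{si}$. For one item these are the oracles of [3]. Then $z_i^0=\max_sr_{si}$ is samplable: multiply each transition probability by $E_{t+1}z_i^0/E_tz_i^0$. By (1), this cover has cost at most $mT$. So (b) holds in that model for arbitrary rewards, with $R$ replaced by $mT$.

### 4.3 Markov matching

Assume unit capacities, and let $B=\lceil1/\varepsilon\rceil\ge2$. Define the following by backward induction on $t$.

- $C_{ti}=E_t\sum_{s>t}d_{si}$.
- $S_t$ consists of the $B$ resources with the largest positive $r_{ti}-C_{ti}$, or all with positive $r_{ti}-C_{ti}$ if there are fewer.
- $d_{ti}=r_{ti}-C_{ti}$ for $i\in S_t$, and $d_{ti}=0$ otherwise.

These depend only on the period and the state, so they are computable in polynomial time.

Set $z_i=B\sum_td_{ti}$, and retain $(t,i)$ if $r_{ti}\le B(C_{ti}+d_{ti})$. We have
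$$E_tz_i=B\Big(\sum_{s\le t}d_{si}+C_{ti}\Big).$$
So (2) holds. Also $z_i$ is samplable, by reweighting transitions as in the remark above. Every edge $(t,i)$ with $i\in S_t$ is retained.

**Lemma 8.** For any adapted $\alpha_t\in[0,1]$, there is a fractional policy $x^\alpha$, supported on the edges with $i\in S_t$, such that
$$\sum_ix^\alpha_{ti}\le\alpha_t,\qquad \ell_i(x^\alpha)\le\frac1B,\qquad \mathrm{val}(x^\alpha)\ge\frac1B\,E\sum_{t,i}\alpha_td_{ti}.$$

*Proof.* Fix $i$. Consider the single-item stopping problem in which $r_{ti}$ is offered with probability $\alpha_t\mathbf 1[i\in S_t]$, using independent coins. Its continuation values satisfy $C_T'=0$ and
$$C'_{t-1}=E_{t-1}\big[C'_t+\alpha_t\mathbf 1[i\in S_t](r_{ti}-C'_t)^+\big].$$
The values $C_{ti}$ satisfy the same recursion with $\alpha\equiv1$. The bracket is nondecreasing in both $C'_t$ and $\alpha_t$, so $C'_t\le C_{ti}$ by induction. Therefore
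$$C_0'=E\sum_t\alpha_t\mathbf 1[i\in S_t](r_{ti}-C_t')^+\ge E\sum_t\alpha_td_{ti}.$$
Let $x^\alpha_{ti}$ be $1/B$ times the probability, over the coins, that the optimal rule stops at $t$. This is adapted and at most $\alpha_t/B$. Since $|S_t|\le B$, all three claims follow. ∎

*Proof of (a).* Taking $\alpha\equiv1$ in Lemma 8 gives $E\sum_iz_i\le B^2\,\mathrm{OPT}$. So the cost is at most $B^2$.

Let $x$ be an optimal policy, and let $\alpha_t$ be its mass on the dropped edges of period $t$. A dropped edge $(t,i)$ has $i\notin S_t$ and
$$r_{ti}-C_{ti}>(1-1/B)r_{ti}>0.$$
It follows that $|S_t|=B$, and that $d_{ti'}\ge(1-1/B)r_{ti}$ for every $i'\in S_t$. So $x^\alpha$ earns at least $1-1/B$ times what $x$ earns on dropped edges.

Replace the dropped part of $x$ by $x^\alpha$, and divide by $1+1/B$. This gives a fractional policy on retained edges, of value at least $(1-2\varepsilon)\mathrm{OPT}$. ∎

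## 5. Rounding: proof of Corollary 2

Our fractional policy never looks at the outcome of rounding. Conditioned on the arrivals and seeds, it is a fixed fractional solution revealed online. We apply two known results.

**Online dependent rounding** (Harris, Li, Raju and Valieva [10, Theorem 1.2], improving the ratio 0.652 of Naor, Srinivasan and Wajc [15]). Suppose a fixed fractional bipartite matching $x$ is revealed one online vertex at a time. An efficient online algorithm outputs a matching that contains each edge $e$ with probability at least $0.68\,x_e$.

Applied to the unit copies, this proves the first claim.

**The magician's problem** (Alaei [2]). Suppose periods are independently *active*, with probabilities that are revealed online and sum to at most $k$. An efficient online rule *opens* each period with probability at least $1-1/\sqrt{k+3}$, before seeing whether it is active. At most $k$ periods are both open and active.

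For the second claim we proceed as in [1]. In each period, independently sample an option from $x_t$. Each resource runs its own rule, with a period counted as active when the sampled option uses that resource. Accept the option if all of its resources have opened the period. Capacities are respected. By the union bound, a sampled option is accepted with probability at least $1-L/\sqrt{k+3}$. ∎

## 6. Token games

Both lower bounds use one construction.

A *token game* is a layered directed graph with a single source $s$ in layer 0. Consecutive layers are grouped into stages. At the start of each stage an exogenous observation is made. The observations so far determine whether each vertex of that stage is *open* or *blocked*. The source is open.

The player advances a token from $s$, one layer at a time. The player wins if the token reaches the last layer using only open vertices.

**The linear program of a game.** Each arc has a variable $f_{uv}\in[0,1]$, which belongs to the stage of $v$. Write $\mathrm{in}(v)$ and $\mathrm{out}(v)$ for inflow and outflow, with $\mathrm{in}(s)=1$. Maximize the inflow to the last layer, subject to
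$$\mathrm{out}(v)\le\mathrm{in}(v),\qquad \mathrm{in}(v)\le\mathbf 1[v\text{ is open}].$$
Zero flow is always a feasible continuation, so this program is tame.

**The matching instance of a game.** Each vertex $v\ne s$ gives two unit resources, $v$ and $v'$. All rewards are 1. For each layer after layer 0, in order, the following requests arrive.

1. For each $v$ in the layer, a *switch* arrives. It is adjacent only to $v'$ if $v$ is open, and only to $v$ if $v$ is blocked.
2. For each $u$ in the previous layer, a *mover* arrives. It is adjacent to the successors of $u$, and also to $u$ and $u'$ if $u\ne s$.

The number $T$ of requests is at most twice the number of vertices.

**Lemma 9.**

(i) If some strategy always wins, then the linear program has value 1, and an integral policy matches all $T$ requests.

(ii) A policy of value $1-\delta$ for the linear program, or a fractional matching policy of value $T-\delta$, yields a strategy that wins with probability at least $1-\delta$. The strategy makes the same simulator calls as the policy.

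*Proof.* (i) Send a unit of flow along the token's path. In the matching, each switch takes its only neighbor. The mover of a visited vertex takes the next vertex of the path, which is open and hence free. Every other mover takes whichever of $u,u'$ its switch left free.

(ii) In the matching case, let $f_{uv}$ be the amount of $u$'s mover assigned to the successor $v$. Define the *leak* at $v$ to be

- $\mathrm{in}(v)$, if $v$ is blocked;
- $(\mathrm{in}(v)-\mathrm{out}(v))^+$, if $v$ is open and not in the last layer;
- 0 otherwise.

In the linear program, the leaks sum to 1 minus the objective.

In the matching, the leak at $v$ is at most the unmatched mass of $v$'s switch and mover. If $v$ is blocked, its switch receives at most $1-\mathrm{in}(v)$. If $v\ne s$ is open and not in the last layer, its two requests together receive at most $(1-\mathrm{in}(v))+1+\mathrm{out}(v)$. The mover of $s$ has unmatched mass $1-\mathrm{out}(s)$.

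So in both cases the expected total leak is at most $\delta$.

Now run the policy. From an open vertex $u$, move the token to $v$ with probability $f_{uv}/\max\{\mathrm{in}(u),\mathrm{out}(u)\}$, and give up with the remaining probability. Condition on the run of the policy. By induction on layers, the token reaches $v$ with probability at most $\mathrm{in}(v)$. So it is lost at $v$ with probability at most the leak at $v$. ∎

We describe games by straight-line programs with a constant number $g$ of registers over a finite field $\mathbb F$. A vertex records the number of instructions executed and the register contents. There are four kinds of instruction.

- *Guess:* the player sets a register freely.
- *Compute:* the registers are updated deterministically.
- *Test:* vertices that violate a fixed condition are blocked.
- *Read:* the player guesses an already observed value, and vertices with the wrong guess are blocked.

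A program with $H$ instructions gives a game with at most $(H+1)|\mathbb F|^g$ vertices.

## 7. The sampling lower bound: proof of Theorem 3

Let $p$ be a prime. Consider the tree whose nodes are the strings over $\mathbb F_p$ of length at most $h$. Give the root a uniform label $\sigma(\emptyset)\in\mathbb F_p$. Give each internal node $v$ an independent uniform $\tau(v)\in\mathbb F_p$, and label its children by
$$\sigma(v\lambda)=\sigma(v)\lambda+\tau(v),\qquad\lambda\in\mathbb F_p .$$

Each labeling defines one law of our family. Under that law, stage $t=1,\dots,h$ reveals an independent uniform $\lambda_t\in\mathbb F_p$. Stage $h$ also reveals the leaf label $\sigma(\lambda_1\cdots\lambda_h)$.

The game is as follows.

- In stage 0, guess $a$ and $c$.
- In stage $t\ge1$, read $\lambda_t$ and set $a\leftarrow a\lambda_t+c$. If $t<h$, guess a new $c$.
- At the end of stage $h$, read the leaf label and test that it equals $a$.

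This uses three registers, so the game has $O(hp^3)$ vertices. A player who knows the labeling always wins, by guessing $a=\sigma(\emptyset)$ and then $c=\tau(v)$ at each node $v$.

**Lemma 10.** Let $v$ be a node of height $n$, and let $Q$ be a fixed set of fewer than $2^n$ leaves below $v$. The conditional law of the labels on $Q$ given $\sigma(v)$ does not depend on $\sigma(v)$.

*Proof.* For $n=0$, the set $Q$ is empty. Let $n\ge1$. Given $\sigma(v)$ and $\tau(v)$, the subtrees of the children are independent, and the law of each depends only on that child's label.

At most one child has $2^{n-1}$ or more leaves of $Q$ below it. For every other child, the law of its part of $Q$ does not depend on its label, by induction. The exceptional child has label $\sigma(v)\lambda+\tau(v)$, which is uniform whatever $\sigma(v)$ is. ∎

A simulator call reveals the label of only one leaf. We may even let the algorithm choose that leaf.

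Fix the algorithm's random bits, and suppose it makes fewer than $2^h$ calls before the first guess. A given transcript occurs exactly when a fixed set of fewer than $2^h$ leaves has specified labels. By Lemma 10, the transcript is independent of $\sigma(\emptyset)$. So the first guess of $a$ is correct with probability $1/p$.

Now suppose $a\neq\sigma(v)$ at the current node $v$. Whatever $c$ was guessed, the equation
$$a\lambda+c=\sigma(v)\lambda+\tau(v)$$
has exactly one solution $\lambda$. The next $\lambda$ is uniform and independent of the labeling and of the past. So $a$ becomes correct with probability $1/p$.

Hence, averaged over labelings, the strategy wins with probability at most $(h+1)/p$. The same bound therefore holds for some fixed labeling.

For the linear program, take a prime $p\ge(h+1)/\delta$ with $p=O(h/\delta)$, and apply Lemma 9.

For matching, take $\delta=1/2$. Then $\mathrm{OPT}=T=O(h^4)$, while an algorithm with fewer than $2^h$ calls earns at most $T-1/2$ under some law. Choosing $h=\Theta(\varepsilon^{-1/4})$ so that $\varepsilon T<1/2$ completes the proof. ∎

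## 8. PSPACE-hardness: proof of Theorem 4

Let $\Psi=Q_1x_1\cdots Q_nx_n\,\phi$ be a quantified Boolean formula, with $\phi$ in conjunctive normal form. Deciding its truth is PSPACE-complete.

We may assume that every variable occurs at most three times. To arrange this, replace the occurrences of $x$ by new innermost existential variables $x^1,\dots,x^l$, and add the implications $x\to x^1\to\dots\to x^l\to x$.

**Arithmetization.** We follow Shen [21]. Consider the list of operators
$$O_1,\dots,O_H\;=\;Q_1,\mathsf L_1,\ Q_2,\mathsf L_1,\mathsf L_2,\ \dots,\ Q_n,\mathsf L_1,\dots,\mathsf L_n .$$
Work over $\mathbb F_q$, where $q$ is the least power of two that is at least $6H|\Psi|$. The operator $O_t$ acts on one variable $x_i$, where $i=i_t$ is its subscript, by
$$O_tf=G_t\big(f|_{x_i=0},\,f|_{x_i=1},\,x_i\big).$$
Here $G_t(\alpha,\beta,x)$ is $\alpha\beta$ for $\forall$, is $\alpha+\beta-\alpha\beta$ for $\exists$, and is $(1-x)\alpha+x\beta$ for $\mathsf L_i$.

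Reading the literal $\neg x$ as $1-x$, define
$$f_H=\prod_{\text{clauses}}\Big(1-\prod_{\text{literals }y}(1-y)\Big),\qquad f_{t-1}=O_tf_t .$$

Every $f_t$ has degree at most 3 in each variable. This holds for $f_H$, the operators $\mathsf L_i$ preserve it, and each quantifier is applied to a multilinear polynomial. The operators $\mathsf L_i$ also preserve values at Boolean points. So $f_0$ is the constant 1 if $\Psi$ is true, and 0 otherwise.

**The game.** The observations are independent uniform $\lambda_1,\dots,\lambda_H\in\mathbb F_q$. Let $\pi_0=0\in\mathbb F_q^n$, and let $\pi_t$ be $\pi_{t-1}$ with coordinate $i_t$ replaced by $\lambda_t$. Each coordinate of $\pi_t$ is either 0 or a particular observed $\lambda_s$. So the program can read it when needed and does not have to store it.

Set $a\leftarrow1$. For $t=1,\dots,H$:

1. Guess a polynomial $g$ of degree at most 3.
2. Read $x=(\pi_{t-1})_{i_t}$, and test that $a=G_t(g(0),g(1),x)$.
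3. Only now is $\lambda_t$ observed. Read it, and set $a\leftarrow g(\lambda_t)$.

Finally, evaluate $f_H(\pi_H)$ clause by clause, and test that it equals $a$.

This takes a constant number of registers. So the game has size polynomial in $|\Psi|$ and can be built in polynomial time.

Let $g_t^*(X)$ be $f_t$ evaluated at $\pi_{t-1}$ with coordinate $i_t$ replaced by $X$. Then $g_t^*$ passes the test in step 2 exactly when $a=f_{t-1}(\pi_{t-1})$. Moreover $g_t^*(\lambda_t)=f_t(\pi_t)$.

If $\Psi$ is true, guessing $g_t^*$ in every round always wins.

If $\Psi$ is false, then initially $a\ne f_0$. Whenever $a\ne f_{t-1}(\pi_{t-1})$, any $g$ that passes the test differs from $g_t^*$. The two then agree at $\lambda_t$ with probability at most $3/q$. So every strategy wins with probability at most
$$3H/q\le1/(2|\Psi|).$$

Reveal each $\lambda_t$ as $\log_2q$ fair coins, one per stage, and perform all reads bit by bit. Then every vertex is always open, always blocked, or open exactly when one particular coin has one particular value.

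**Linear programs.** In the stage where a coin is tossed, add a variable $e$ constrained to equal the coin. Copy $e$ through all later stages by equality constraints. The constraint of a vertex that depends on this coin becomes $\mathrm{in}(v)\le e$ or $\mathrm{in}(v)\le1-e$.

The resulting program is tame, and its only randomness is one independent coin per stage. Its size $N$ is polynomial in $|\Psi|$. By Lemma 9, its value is 1 if $\Psi$ is true. Otherwise its value is at most $1/(2|\Psi|)\le N^{-c}$, for a suitable constant $c>0$.

**Matching.** Let the switch of each coin-dependent vertex arrive early, immediately after its coin is tossed. This reveals nothing new, and the proof of Lemma 9 is unchanged.

Every request now depends only on the period and the latest coin. The latest coin is a two-state Markov chain, which in each period either stays put or is tossed afresh. By Lemma 9, $\mathrm{OPT}=T$ if $\Psi$ is true, and $\mathrm{OPT}\le T-1/2$ otherwise.

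Finally, suppose a $(1-\varepsilon)$-optimal policy could be executed in time $\mathrm{poly}(N,1/\varepsilon)$. Take $\varepsilon=1/(8T)$, and estimate the policy's value to within $1/8$ from $O(T^2)$ independent runs. This decides $\Psi$ in BPP. ∎

## 9. What remains open

The exponents in Theorem 1 are large, so the theorem classifies the problem and is not a practical method. Theorem 3 shows that exponential dependence on a power of $1/\varepsilon$ is necessary with a simulator, but the right power is unknown.

We have not determined whether the $\log^*R$ term in (b) can be removed, or whether general packing has a polynomial-time scheme. The best ratio for integral matching with unit capacities is also open. By Theorem 1, any improvement in online dependent rounding now carries over to correlated arrivals.
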